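\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{question*}{Question}
\newtheorem*{claim*}{Claim}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{fact}{Fact}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\spn}[1]{\langle #1\rangle}

\title{Two-fold simple $\Z^d$-actions are simple}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
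An ergodic system is \textit{two-fold simple} if each of its ergodic two-fold self-joinings is the product measure or lies on a graph. It is a long-standing question whether this determines the self-joinings of higher order, and in particular whether two-fold minimal self-joinings imply minimal self-joinings of all orders.

We give a positive answer for actions of all finitely generated abelian groups, including $\Z$. We also find all countable abelian groups for which the implication for minimal self-joinings fails: they are the groups that map onto $K^\times/\Phi$, where $K$ is an infinite field and $\Phi$ is a finite subgroup. The proofs attach a projective space over a division ring to any counterexample.
\end{abstract}
\maketitle

\section{Introduction}

Let a countable abelian group $G$ act ergodically on a standard probability space $(X,\mu)$. Rudolph \cite{Rud} introduced systems with \textit{minimal self-joinings} (MSJ), whose ergodic self-joinings are all built from product measures and graphs of elements of $G$. Allowing graphs of arbitrary elements of the centralizer leads to the \textit{simple} systems of Veech \cite{Vee} and of del Junco and Rudolph \cite{dJR}. Each property has an $N$-fold version for every $N\geq2$ (see Section \ref{sec:joi}). Most applications need all orders, and the following question has accompanied the subject since these papers.

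\begin{question*}
Is every two-fold simple system simple of all orders? In particular, do two-fold minimal self-joinings imply minimal self-joinings of all orders?
\end{question*}

King \cite{King} showed that order four implies all orders. Glasner, Host and Rudolph \cite{GHR} lowered this to order three for $G=\Z$; see \cite{Ryz08} for other abelian groups. The step from two to three is known under extra hypotheses, such as singular spectrum \cite{Host} or, for MSJ, finite rank or three-fold mixing \cite{Ryz93,Ryz97}. It is also known for flows \cite{Ryz97,RT}. In a survey from July 2026, Ryzhikov \cite{Ryz26} records the problem for MSJ as open, with no progress in thirty years.

We answer the question for $\Z$ and for all $\Z^d$, with no extra hypothesis on the action.

\begin{Main}\label{mainA}
Let $G$ be a finitely generated abelian group. Every two-fold simple action of $G$ is simple of all orders. In particular, every action of $G$ with two-fold minimal self-joinings has minimal self-joinings of all orders.
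\end{Main}

For $G=\Z$, the second assertion is tied by \cite{GHR,Ryz97} to Rokhlin's problem on multiple mixing. We use no result on multiple mixing, and for $\Z^d$ with $d\geq2$ mixing does not imply three-fold mixing, as Ledrappier \cite{Led} showed. Instead, multiple mixing comes out as a consequence.

\begin{Main}\label{mainB}
Every mixing two-fold simple action of a finitely generated abelian group is mixing of all orders.
\end{Main}

Theorem \ref{mainA} does not extend to all countable abelian groups. For minimal self-joinings we can say exactly when it does.

\begin{Main}\label{mainC}
For a countable abelian group $G$, the following are equivalent:
\begin{itemize}
\item[i)] Some action of $G$ has two-fold MSJ but not MSJ of all orders.
\item[ii)] Some action of $G$ has two-fold MSJ but not three-fold MSJ.
\item[iii)] There are an infinite field $K$, a finite subgroup $\Phi\subset K^\times$, and a surjective homomorphism $G\to K^\times/\Phi$.
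\end{itemize}
If $G\cong K^\times/\Phi$, the action in ii) can be taken to be mixing.
\end{Main}

Our starting point is the work of Kanigowski, Kasprzak and Lorenzo-Laguno \cite{KKL} on the IC-rigidity of Kra and Schmieding \cite{KS}. They take several points of a subset of $X$, regard their joint statistics as a self-joining, and use MSJ of all orders to conclude, for the systems they study, that an invariant random compact set is either very small or all of $X$. We run this mechanism in the opposite direction, from the dichotomy to the joinings of higher order. For an invariant random \textit{measure}, two sample points already give the dichotomy (Proposition \ref{prop:dich}); arguments of this kind for conditional measures go back to \cite{Vee,dJR}. The dichotomy makes stochastic dependence between copies of $X$ behave like linear dependence between vectors.

The new step is to sample twice from a random measure on $X\times X$. This shows that, in a counterexample, the copies of $X$ give rise to a projective space over a division ring $K$ (Lemma \ref{lem:key} and Theorem \ref{thm:proj}). The transvections of this space yield a nontrivial joining of $X$ with an action by automorphisms of a compact abelian group. When $G$ is finitely generated, the periodic points of that action rule out such a joining.

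Two other ideas are borrowed. The elementary Lemma \ref{lem:two} is the observation behind King's theorem \cite{King}. The passage from a dependence relation to a projective space is modelled on the treatment of locally modular types in geometric stability theory \cite{Hru,Pil}, although no model theory is needed here.

\subsection*{Plan of the paper}
Section \ref{sec:prelim} collects definitions and classical facts, and Section \ref{sec:aux} contains four short lemmas. In Section \ref{sec:geom} we construct the projective space, and in Section \ref{sec:lin} we study its symmetries. Theorems \ref{mainA} and \ref{mainB} are proved in Section \ref{sec:fg}, and Theorem \ref{mainC} in Section \ref{sec:fields}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Ergodicity and weak mixing}
Throughout, $G$ is a countable abelian group, and a \textit{system} is a measure-preserving action of $G$ on a standard probability space. Maps and $\sigma$-algebras are considered modulo null sets. We identify factors with invariant $\sigma$-algebras.

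A group of measure-preserving transformations is \textit{weakly mixing} if the space $L^2_0$ of functions of mean zero has no nonzero finite-dimensional invariant subspace. This property passes to subgroups of finite index. We will use the following facts; see \cite{Gla}, and \cite{Fur,Zim} for Fact \ref{fact:FZ}.

\begin{fact}[Ergodic components]\label{fact:erg}
If an equivariant map sends an invariant measure to an ergodic measure $\nu$, then it sends almost every ergodic component to $\nu$.
\end{fact}

\begin{fact}[Products]\label{fact:wm}
Suppose a group acts on two probability spaces, and the first action is weakly mixing. Then every invariant $L^2$ function on the product depends only on the second coordinate.
\end{fact}

\begin{fact}[Furstenberg--Zimmer]\label{fact:FZ}
Let $\cA$ be a factor of an ergodic system $\Omega$, and let $\cD\supset\cA$ be the maximal distal extension of $\cA$ in $\Omega$. Then the relatively independent joining $\Omega\times_{\cD}\Omega$ is ergodic. Moreover, every weakly mixing factor of $\Omega$ which is independent of $\cA$ is independent of $\cD$.
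\end{fact}

The last assertion is a case of the relative disjointness of distal and weakly mixing extensions.

\subsection{Joinings}\label{sec:joi}
Let $(X,G,\mu)$ be ergodic. Its \textit{centralizer} $C$ is the group of invertible measure-preserving maps commuting with the action. An \textit{$N$-fold self-joining} is a probability measure on $X^{\times N}$ which is invariant under the diagonal action and has all marginals equal to $\mu$. It is \textit{off-diagonal} if it is the image of $\mu$ under $x\mapsto(S_1x,\dots,S_Nx)$ for some $S_i\in C$.

\begin{defn}[Simplicity and minimal self-joinings]
The system is \textit{$N$-fold simple} if each ergodic $N$-fold self-joining is, up to the order of the coordinates, a product of off-diagonal ones. It has \textit{$N$-fold MSJ} if, in addition, every element of $C$ is given by an element of $G$.
\end{defn}

Two-fold self-joinings correspond to Markov operators on $L^2(\mu)$ commuting with $G$. Here an operator $Q$ is \textit{Markov} if it preserves positivity and $Q1=1$, $Q^*1=1$.

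\subsection{Pregeometries and projective spaces}

\begin{defn}[Pregeometry]
A \textit{pregeometry} on a set $M$ is a monotone operation $\cl$ on its subsets such that:
\begin{itemize}
\item $B\subset\cl(B)=\cl(\cl(B))$;
\item every element of $\cl(B)$ lies in $\cl(B_0)$ for some finite $B_0\subset B$;
\item (exchange) if $a\in\cl(B,b)\setminus\cl(B)$, then $b\in\cl(B,a)$.
\end{itemize}
\end{defn}

Here $\cl(B,b)$ stands for $\cl(B\cup\{b\})$. A set is \textit{independent} if none of its elements lies in the closure of the others. Bases and dimension are defined as in linear algebra. Closed sets of dimension one and two are called \textit{points} and \textit{lines}. The next two facts are classical; see \cite{Baer}.

\begin{fact}[Veblen--Young]\label{fact:VY}
Suppose a pregeometry of dimension four has the following properties:
\begin{itemize}
\item[a)] if $B$ is finite and nonempty and $a\in\cl(B,b)$, then $a\in\cl(b,c)$ for some $c\in\cl(B)$;
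\item[b)] every line contains at least three points.
\end{itemize}
Then its lattice of closed sets is isomorphic to the lattice of subspaces of a four-dimensional right vector space $V$ over a division ring $K$.
\end{fact}

Indeed, a) says that closures are obtained by repeatedly joining points by lines, and together with exchange it shows that coplanar lines meet. With b), these are the axioms of a projective $3$-space.

\begin{fact}[Fundamental theorem of projective geometry]\label{fact:FT}
Every automorphism of the lattice of subspaces of $V$ is induced by a semilinear bijection. A semilinear bijection fixing every one-dimensional subspace of a subspace $W$ with $\dim W\geq2$ has the form $v\mapsto v\alpha$ on $W$, for a single $\alpha\in K^\times$.
\end{fact}

\section{Auxiliary lemmas}\label{sec:aux}

\begin{lem}\label{lem:two}
Let $\kappa$ be a random probability measure on a standard Borel space, with $\E\kappa=\nu$. If $\E(\kappa\times\kappa)=\nu\times\nu$, then $\kappa=\nu$ almost surely.
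\end{lem}
\begin{proof}
For each Borel set $A$, the random variable $\kappa(A)$ has mean $\nu(A)$ and variance zero.
\end{proof}

\begin{lem}\label{lem:bessel}
If $a_1,\dots,a_n$ are pairwise independent random variables and $\psi\in L^2$, then
\[
\sum_{i=1}^n\big\|\E(\psi\mid a_i)-\E\psi\big\|_2^2\leq\|\psi\|_2^2.
\]
\end{lem}
\begin{proof}
The spaces of mean zero functions of the variables $a_i$ are mutually orthogonal.
\end{proof}

\begin{lem}\label{lem:comm}
If $(X,G,\mu)$ is weakly mixing, then every ergodic subgroup $H\subset C$ is weakly mixing.
\end{lem}
\begin{proof}
Fix an irreducible unitary representation of $H$ on $\mathbb C^n$. The pointwise inner product of two $H$-equivariant maps $X\to\mathbb C^n$ is $H$-invariant, hence constant. So these maps form a space of dimension at most $n$, and the corresponding isotypic subspace of $L^2_0(\mu)$ is finite-dimensional. That subspace is $G$-invariant, so it is zero.
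\end{proof}

\begin{lem}\label{lem:index}
Let $(X,G,\mu)$ be weakly mixing and two-fold simple. A Markov operator on $L^2(\mu)$ which commutes with a subgroup $G_1\subset G$ of finite index commutes with $G$.
\end{lem}
\begin{proof}
As $\mu$ is $G_1$-ergodic, it suffices to show that every ergodic two-fold self-joining $\lambda$ of the $G_1$-action is $G$-invariant. The average $\bar\lambda$ of its translates over $G/G_1$ is an ergodic self-joining of the $G$-action. By two-fold simplicity, $\bar\lambda$ defines a system isomorphic to $X$ or to $X\times X$, so it is $G_1$-ergodic. Since $\lambda\ll\bar\lambda$, we get $\lambda=\bar\lambda$.
\end{proof}

\section{A counterexample defines a projective space}\label{sec:geom}

In this section and the next, $G$ is any countable abelian group, and \textit{we assume that $(X,G,\mu)$ is two-fold simple but not simple of all orders}.

Then $X$ is not a single point, and it is weakly mixing. Otherwise $\mu\times\mu$ is not ergodic, so any two coordinates of an ergodic self-joining are related by an element of $C$, and the joining is off-diagonal.

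Take an ergodic self-joining which is not a product of off-diagonal ones, and keep one coordinate from each class of coordinates related by $C$. The result is pairwise independent but is not the product measure. Passing to a minimal dependent set of coordinates, we obtain $N\geq3$ and an ergodic $N$-fold self-joining
\begin{equation}\label{eq:lambda}
\lambda\neq\mu^{\times N}\quad\text{under which any $N-1$ coordinates are independent.}
\end{equation}

\subsection{Dependence between copies}

\begin{defn}[Copies]
Let $(\Omega,G,P)$ be an ergodic system. A \textit{copy} is a factor map $a:\Omega\to X$, and $M$ denotes the set of all copies. For a factor $\cA$, we let $\cl(\cA)$ be the set of copies which are not independent of $\cA$. For $B\subset M$, we put $\cl(B)=\cl(\sigma(B))$, where $\sigma(B)$ is the factor generated by $B$.
\end{defn}

The joint law of finitely many copies is an ergodic self-joining. Thus two-fold simplicity says that $\cl(a)=\{Sa:S\in C\}$.

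\begin{prop}\label{prop:dich}
For every factor $\cA$ there is a factor $\cD\supset\cA$ such that each copy in $\cl(\cA)$ is $\cD$-measurable, and each copy outside $\cl(\cA)$ is independent of $\cD$. Consequently, $B\subset\cl(\cA)$ implies $\cl(B)\subset\cl(\cA)$.
\end{prop}
\begin{proof}
Let $\cD$ be as in Fact \ref{fact:FZ}, which gives the assertion about copies outside $\cl(\cA)$. Take $a\in\cl(\cA)$, and let $\kappa$ be its conditional law given $\cD$. The self-joining $\E(\kappa\times\kappa)$ is a factor of $\Omega\times_\cD\Omega$, so it is ergodic. By Lemma \ref{lem:two} it is not $\mu\times\mu$. Hence it lies on a graph, and so does $\kappa\times\kappa$ almost surely. By Fubini's theorem $\kappa$ is a point mass, so $a$ is $\cD$-measurable.

Finally, if $B\subset\cl(\cA)$ then $\sigma(B)\subset\cD$, so $\cl(B)\subset\cl(\cD)=\cl(\cA)$.
\end{proof}

\begin{cor}\label{cor:pregeom}
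The operation $\cl$ is a pregeometry on $M$. Its independent sets are the stochastically independent sets of copies.
\end{cor}
\begin{proof}
No copy is independent of itself, and Proposition \ref{prop:dich} gives $\cl(\cl(B))=\cl(B)$. Independence from $\sigma(B)$ can be tested on finite subsets of $B$. If $a\notin\cl(B)$ and $b\notin\cl(B,a)$, then $\sigma(B),a,b$ are jointly independent, so $a\notin\cl(B,b)$. This is the exchange property. The last assertion follows from the definitions.
\end{proof}

\subsection{A system with enough copies}

\begin{prop}\label{prop:sat}
There is an ergodic system $\Omega$ such that:
\begin{itemize}
\item[a)] $M$ generates the $\sigma$-algebra of $\Omega$ and has a countably infinite basis $J$;
\item[b)] every ergodic joining of $\Omega$ with $X$ is the product measure or lies on the graph of a copy.
\end{itemize}
\end{prop}
\begin{proof}
Let $\Omega_0=(X^\N,\mu^{\times\N})$, and let $J$ be the set of its coordinates. We define ergodic systems $\Omega_\xi$ for countable ordinals $\xi$. If $\Omega_\xi$ satisfies b), we stop. Otherwise we let $\Omega_{\xi+1}$ be a joining violating b), and we call its new coordinate $a_\xi$. At limit ordinals we take inverse limits.

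By induction and Proposition \ref{prop:dich}, each $a_\xi$ lies in $\cl(J)$. Since $a_\xi$ is not a function on $\Omega_\xi$, the copies $a_\xi$ are pairwise independent. Fix a dense sequence $(\psi_n)$ in $L^2(\Omega_0)$. For each $\xi$, some $\E(\psi_n\mid a_\xi)$ is nonconstant. For each $n$ this happens for only countably many $\xi$, by Lemma \ref{lem:bessel}. So the construction stops at a countable ordinal, and the resulting system is standard and satisfies b). It is generated by copies in $\cl(J)$, which gives a).
\end{proof}

We fix this system from now on. An \textit{automorphism} is an element $\gamma$ of the centralizer of $\Omega$. It acts on copies and on functions by $\gamma a=a\circ\gamma^{-1}$. This action preserves joint laws, hence also $\cl$, and it satisfies $\gamma(Sa)=S(\gamma a)$ for $S\in C$.

\begin{lem}\label{lem:ext}
Let $B\subset M$, and let $\theta:B\to M$ preserve joint laws. If $\cl(B)=\cl(\theta B)=M$, then $\theta$ is the restriction of an automorphism.
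\end{lem}
\begin{proof}
The map $\theta$ identifies the factors $\sigma(B)$ and $\sigma(\theta B)$. Form the relatively independent joining of $\Omega$ with itself over this identification. By Fact \ref{fact:erg}, a typical ergodic component is a self-joining of $\Omega$ under which $b(\omega)=(\theta b)(\omega')$ almost surely, for each $b\in B$.

For any $a\in M=\cl(\theta B)$, the variable $a(\omega')$ is not independent of $\omega$. By Proposition \ref{prop:sat} b), it is a function of $\omega$. Since $M$ generates, $\omega'$ is a function of $\omega$, and by symmetry $\omega$ is a function of $\omega'$. So the joining is the graph of the required automorphism.
\end{proof}

The following lemma is the heart of the proof. It says that, after adding one independent copy, a dependence between $a$ and $b$ over any set $B$ is accounted for by a single copy.

\begin{lem}\label{lem:key}
Let $B\subset M$ and $a,b,o\in M$ satisfy
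\[
b\notin\cl(B),\qquad a\in\cl(B,b),\qquad o\notin\cl(B,b).
\]
Then there is $c\in\cl(B,o)$ such that $a\in\cl(o,b,c)$.
\end{lem}
\begin{proof}
If $a\in\cl(b)$, take $c=o$. So assume that $(a,b)$ has law $\mu^{\times2}$. Let $\pi$ be a factor map generating $\sigma(B)$, and let $\kappa$ be the conditional law of $(a,b)$ given $\pi$. Since $a\in\cl(B,b)$, the measure $\kappa$ is not almost surely equal to $\mu^{\times2}$.

Let $\eta_{s,x}$ be the conditional law of $a$ given $(\pi,b)=(s,x)$. The pairs $(\pi,b)$ and $(\pi,o)$ have the same law, so
\[
\tilde P=\int\delta_\omega\times\eta_{\pi(\omega),o(\omega)}\,dP(\omega)
\]
is a well-defined invariant measure on $\Omega\times X$. Call its last coordinate $c$. Then $(\pi,o,c)$ has the same law as $(\pi,b,a)$. Moreover, $o$ is independent of $(\pi,b,a)$, because $\cl(B,b,a)=\cl(B,b)$. It follows that, given $\pi$, the pairs $(a,b)$ and $(c,o)$ are independent samples from $\kappa$. By Lemma \ref{lem:two}, the law of $(a,b,c,o)$ under $\tilde P$ is not $\mu^{\times4}$.

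Using Fact \ref{fact:erg}, choose an ergodic component of $\tilde P$ which projects to $P$, which gives $(\pi,o,c)$ the law of $(\pi,b,a)$, and under which $a,b,c,o$ are not jointly independent. In this component $c$ is not independent of $(\pi,o)$. So by Proposition \ref{prop:sat} b), $c$ is a copy in $\Omega$, and $c\in\cl(B,o)$.

The copies $c$ and $o$ are independent, since $a$ and $b$ are. By exchange, $b\notin\cl(B,o)$. Thus $o,c,b$ are jointly independent while $o,c,b,a$ are not, which means that $a\in\cl(o,b,c)$.
\end{proof}

\subsection{The projective space}
Write $J=O\sqcup\{w,w',y,z\}$, and put
\[
\spn{B}=\cl(O\cup B)\qquad\text{for }B\subset M.
\]
This is a pregeometry on $M$ of dimension four, with basis $w,w',y,z$.

\begin{thm}\label{thm:proj}
The closed sets of $\spn{\cdot}$ form the lattice of subspaces of a four-dimensional right vector space $V$ over a division ring $K$.
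\end{thm}
\begin{proof}
We check the two hypotheses of Fact \ref{fact:VY}.

For a), let $B$ be finite and $a\in\spn{B,b}$. If $b\in\spn B$, take $c=a$. Otherwise choose a finite set $O_0\subset O$ with $a\in\cl(O_0\cup B,b)$. As $O$ is infinite and independent, some $o\in O$ lies outside this closure. Lemma \ref{lem:key}, applied to $O_0\cup B$, gives $c\in\spn B$ with $a\in\spn{b,c}$.

For b), let $\spn{a,b}$ be a line, and pick distinct $o_1,\dots,o_{N-3}\in O$. The $N-1$ copies $a,b,o_1,\dots,o_{N-3}$ are independent. Identify them with the first $N-1$ coordinates of the joining $\lambda$ from \eqref{eq:lambda}, join $\Omega$ and $\lambda$ relatively independently over this common factor, and take a typical ergodic component. By Proposition \ref{prop:sat} b), we obtain $c\in M$ such that $(a,b,o_1,\dots,o_{N-3},c)$ has law $\lambda$. Each of these $N$ copies lies in the closure of the others. Hence $c\in\spn{a,b}$, $a\in\spn{b,c}$ and $b\in\spn{a,c}$, so $\spn c$ is a third point of the line.
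\end{proof}

\section{Automorphisms and transvections}\label{sec:lin}

We now let automorphisms of $\Omega$ act linearly on $V$, and we use this action to relate $X$ to the additive group of $K$.

\subsection{A linear representation}
We say that $a\in M$ \textit{represents} a nonzero vector $v$ if $\spn a$ corresponds to $vK$. Choose a basis $e_w,e_{w'},e_y,e_z$ of $V$ represented by $w,w',y,z$, and put
\[
W=e_wK+e_{w'}K,\qquad F=\cl(w,w',y,z).
\]
Note that $F$ is a closure taken without $O$. Each $o\in O$ lies outside the closure of $F\cup(O\setminus\{o\})$, so $\sigma(O)$ and $\sigma(F)$ are independent. Therefore
\begin{equation}\label{eq:F}
F\cap\spn B=\cl(B)\qquad\text{for all }B\subset F.
\end{equation}

\begin{lem}\label{lem:real}
Let $p,q,r$ be distinct elements of $\{w,w',y,z\}$, and let $\beta\in K$. Some $c\in\cl(p,q,r)$ represents a vector of the form $e_p+e_q\beta+e_r\delta$ with $\delta\in K$.
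\end{lem}
\begin{proof}
If $\beta=0$, take $c=p$. Otherwise let $u\in M$ represent $e_p+e_q\beta$. Apply Lemma \ref{lem:key} with $B=O\cup\{u\}$ and $(a,b,o)=(p,q,r)$. We get $c\in\spn{u,r}$ with $p\in\cl(r,q,c)$. By exchange, $c\in\cl(p,q,r)$. Since $p\notin\spn{q,r}$, we have $c\notin\spn r$, so $c$ represents a vector of the stated form.
\end{proof}

Let $\Gamma$ be the group of automorphisms which fix every element of $\spn{w,w'}$ and map $F$ onto itself. Each $\gamma\in\Gamma$ acts on the subspaces of $V$ and fixes all subspaces of $W$. By Fact \ref{fact:FT}, this action is induced by a unique semilinear map $L_\gamma$ which is the identity on $W$, and such a map is linear. We obtain a homomorphism
\[
L:\Gamma\to\mathrm{GL}(V).
\]
We write $\diag(\alpha,\alpha')$ and $t_\beta$ for the linear maps which are the identity on $W$ and satisfy
\[
\diag(\alpha,\alpha'):\ e_y\mapsto e_y\alpha,\ \ e_z\mapsto e_z\alpha',
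\qquad\qquad
t_\beta:\ e_y\mapsto e_y,\ \ e_z\mapsto e_z+e_y\beta.
\]

\begin{lem}\label{lem:move}
Let $\{w,w',p,q\}$ and $\{w,w',p,q'\}$ be bases of $F$. There is $\gamma\in\Gamma$ with $\gamma p=p$ and $\gamma q=q'$ such that $L_\gamma$ is the identity on the subspace corresponding to $\spn{w,w',p}$.
\end{lem}
\begin{proof}
Put $H=\spn{w,w',p}$. By \eqref{eq:F}, both $q$ and $q'$ are independent of $\sigma(H)$. So the map fixing each element of $H$ and sending $q$ to $q'$ preserves joint laws. By Lemma \ref{lem:ext} it extends to an automorphism $\gamma$. Since $\gamma$ maps a basis of $F$ to a basis of $F$, it lies in $\Gamma$. The assertion about $L_\gamma$ follows from Fact \ref{fact:FT}.
\end{proof}

By \eqref{eq:F}, if $\gamma\in\Gamma$ fixes the point $\spn a$ for some $a\in F$, then $\gamma a=Sa$ for a unique $S\in C$. In particular, for $q\in\{y,z\}$ the kernel of $L$ acts on $q$ through the subgroup
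\[
C_q=\{S\in C:\ \gamma q=Sq\text{ for some }\gamma\in\ker L\}.
\]

\begin{lem}\label{lem:kernel}
Neither $C_y$ nor $C_z$ is ergodic on $X$.
\end{lem}
\begin{proof}
Suppose $C_q$ is ergodic. By Lemma \ref{lem:comm} it is weakly mixing. By Lemma \ref{lem:real}, some $c\in\cl(q,w',w)$ represents a vector $e_q+e_{w'}+e_w\delta$. Then $c$ is independent of $q$, and $c$ is independent of $(w,w')$.

Let $\psi$ be a bounded function of $(w,w')$, and write $\E(\psi\mid q,c)=\Psi(q,c)$ with $\Psi\in L^2(\mu\times\mu)$. Each $\gamma\in\ker L$ sends $(w,w',q,c)$ to $(w,w',Sq,S'c)$ for some $S,S'\in C$, so $\Psi\circ(S\times S')=\Psi$. The pairs $(S,S')$ form a group whose first projection is $C_q$. By Fact \ref{fact:wm}, $\Psi$ depends only on its second variable. Hence $\E(\psi\mid q,c)=\E(\psi\mid c)=\E\psi$. So $w,w',q,c$ are jointly independent, contradicting $c\in\cl(q,w',w)$.
\end{proof}

\begin{lem}\label{lem:finite}
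The group $D_0=\{\gamma\in\Gamma:\gamma y=y,\ \gamma z=z\}$ has finite image under $L$.
\end{lem}
\begin{proof}
Let $u$ represent $e_w+e_y+e_z$. Since $u\in\cl(J)$, there is a $\sigma(J)$-measurable $\psi\in L^2$ with $\E(\psi\mid u)$ nonconstant. Every $\gamma\in D_0$ fixes $\psi$, so the positive number $\|\E(\psi\mid\gamma u)-\E\psi\|_2$ does not depend on $\gamma$. Copies spanning distinct points are independent, so by Lemma \ref{lem:bessel} there are only finitely many points $\spn{\gamma u}$. Finally, $L_\gamma$ has the form $\diag(\alpha,\alpha')$, and it is determined by $\spn{\gamma u}$ because $\gamma u$ represents $e_w+e_y\alpha+e_z\alpha'$.
\end{proof}

\subsection{Transvections}
As $G$ is abelian, its elements act as elements of $C$. Consider the subgroup
\[
\tilde G=\big\{(g,\rho)\in G\times K^\times:\ \text{some }h\in\Gamma\text{ has }hy=gy,\ hz=z,\ L_h=\diag(\rho,1)\big\}.
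\]

\begin{lem}\label{lem:Gt}
The projection $\tilde G\to G$ is onto and has finite kernel. The projection $\tilde G\to K^\times$ has infinite image.
\end{lem}
\begin{proof}
Surjectivity is Lemma \ref{lem:move} with $(p,q,q')=(z,y,gy)$, and the kernel is finite by Lemma \ref{lem:finite}. If the image in $K^\times$ were finite, then $G_1=\{g:(g,1)\in\tilde G\}$ would have finite index in $G$, and so would be ergodic on $X$. But $G_1$ acts by elements of $C_y$, contradicting Lemma \ref{lem:kernel}.
\end{proof}

\begin{prop}\label{prop:trans}
For every $\beta\in K$ there is $u_\beta\in\Gamma$ with $u_\beta y=y$ and $L_{u_\beta}=t_\beta$.
\end{prop}
\begin{proof}
Fix $(g,\rho)\in\tilde G$ with $\rho\neq1$, and a corresponding $h\in\Gamma$. Put $\alpha=(1-\rho)^{-1}\beta$. By Lemma \ref{lem:real}, some $c\in F$ represents a vector $e_z+e_y\alpha+e_w\delta$. By Lemma \ref{lem:move}, there is $\gamma\in\Gamma$ with $\gamma y=y$ and $\gamma z=c$ such that $L_\gamma$ is the identity on $W+e_yK$.

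Let $h'=\gamma h\gamma^{-1}$. Then $h'y=gy$ and $L_{h'}e_y=e_y\rho$, and $L_{h'}$ is the identity on
\[
L_\gamma(W+e_zK)=W+(e_z+e_y\alpha)K.
\]
So $u_\beta=h'h^{-1}$ fixes $y$, the map $L_{u_\beta}$ fixes $e_y$, and
\[
L_{u_\beta}e_z=L_{h'}e_z=(e_z+e_y\alpha)-e_y\rho\alpha=e_z+e_y\beta.\qedhere
\]
\end{proof}

The transvections $t_\beta$ form a copy of the additive group of $K$. Their matrix coefficients, conditioned on $y$, give functions on $X$.

\begin{prop}\label{prop:phi}
There are functions $\phi_\beta\in L^\infty(\mu)$, $\beta\in K$, such that:
\begin{itemize}
\item[a)] $\phi_0=1$, the function $\phi_1$ is nonzero, and $\int\phi_\beta\,d\mu=0$ for $\beta\neq0$;
\item[b)] for all $\beta_1,\dots,\beta_n\in K$, the matrix $(\phi_{\beta_i-\beta_j}(x))_{i,j}$ is positive semidefinite for almost every $x$;
\item[c)] $\phi_{\rho\beta}=\phi_\beta\circ g$ for all $(g,\rho)\in\tilde G$ and $\beta\in K$.
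\end{itemize}
\end{prop}
\begin{proof}
Take $u_0$ to be the identity, and put $z_\beta=u_\beta z\in F$. This copy represents $e_z+e_y\beta$, so $y$ and the copies $z_\beta$ are pairwise independent. Let $\cI$ be the $\sigma$-algebra of $C_z$-invariant subsets of $X$. It is a factor of $X$, and it is nontrivial by Lemma \ref{lem:kernel}.

\begin{claim*}
There is a bounded $\cI$-measurable function $f$ with $\int f\,d\mu=0$ and $\|f\|_2=1$ such that $\E\big(f(z_1)\overline{f(z)}\mid y\big)\neq0$.
\end{claim*}
\begin{proof}
Let $\cA=z^{-1}\cI\vee z_1^{-1}\cI$. Since $\cI$ is nontrivial, $z,z_1\in\cl(\cA)$. By \eqref{eq:F} we have $y\in\cl(z,z_1)$, so $y\in\cl(\cA)$ by Proposition \ref{prop:dich}. Hence $\E\big(f'(z_1)\overline{f''(z)}\mid y\big)$ is nonconstant for some bounded $\cI$-measurable $f',f''$. By pairwise independence, this stays true after subtracting the means of $f'$ and $f''$. Polarization over $\mathbb C$ gives the claim.
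\end{proof}

Put $f_\beta=f(z_\beta)$, and define $\phi_\beta$ by
\[
\phi_\beta(y)=\E\big(f_\beta\overline{f_0}\mid y\big).
\]
Property a) follows from the claim and pairwise independence.

The function $f_0=f(z)$ is fixed by $\ker L$. Therefore
\begin{equation}\label{eq:welldef}
\gamma f_0=f_\beta\qquad\text{for every }\gamma\in\Gamma\text{ with }L_\gamma=t_\beta.
\end{equation}
In particular $u_\alpha f_\beta=f_{\alpha+\beta}$. Since $u_\alpha y=y$, we get
\[
\phi_{\beta_i-\beta_j}(y)=\E\big(f_{\beta_i}\overline{f_{\beta_j}}\mid y\big),
\]
which proves b).

Now let $h\in\Gamma$ correspond to $(g,\rho)\in\tilde G$. Then $hf_0=f_0$ and $L_ht_\beta L_h^{-1}=t_{\rho\beta}$. So \eqref{eq:welldef} gives $hf_\beta=hu_\beta h^{-1}f_0=f_{\rho\beta}$. Thus $(gy,f_{\rho\beta},f_0)$ has the same law as $(y,f_\beta,f_0)$, and
\[
\phi_{\rho\beta}(y)=\E\big(f_{\rho\beta}\overline{f_0}\mid gy\big)=\phi_\beta(gy).\qedhere
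\]
\end{proof}

\section{Actions of finitely generated abelian groups}\label{sec:fg}

We need the following form of the Nullstellensatz; see \cite[Theorem 4.19]{Eis}.

\begin{fact}\label{fact:null}
In a commutative domain which is finitely generated as a ring, every maximal ideal has finite index, and the intersection of the maximal ideals is zero.
\end{fact}

\begin{proof}[Proof of Theorem \ref{mainA}]
Suppose $X$ is two-fold simple but not simple of all orders, and let $K$, $\tilde G$ and $\phi_\beta$ be as in Section \ref{sec:lin}. By Lemma \ref{lem:Gt}, the group $\tilde G$ is finitely generated and has finite commutator subgroup. Each generator then has finitely many conjugates, so the center $G_0$ of $\tilde G$ has finite index.

Let $U$ be the image of $G_0$ in $K^\times$. It is an infinite finitely generated abelian group. The subring $R\subset K$ generated by $U$ is a finitely generated commutative domain. Let $\hat R$ be the compact dual of its additive group, with Haar measure, and let $U$ act on it by $(\rho p)(\beta)=p(\rho\beta)$.

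The characters of $R$ which are trivial on some ideal of finite index have finite $U$-orbits. They form a subgroup of $\hat R$, which separates the elements of $R$ by Fact \ref{fact:null}. Hence the points with finite $U$-orbit are dense in $\hat R$.

By Proposition \ref{prop:phi} and Bochner's theorem, for almost every $x$ there is a probability measure $\nu_x$ on $\hat R$ with
\[
\int p(\beta)\,d\nu_x(p)=\phi_\beta(x)\qquad\text{for all }\beta\in R.
\]
By a), the average of the measures $\nu_x$ is the Haar measure. So $A\psi(x)=\int\psi\,d\nu_x$ defines a Markov operator $A:L^2(\hat R)\to L^2(\mu)$. By c), it satisfies $A(\psi\circ\rho)=(A\psi)\circ g$ for $(g,\rho)\in G_0$.

For $p\in\hat R$, let $\tau_p$ be the operator of translation by $p$ on $L^2(\hat R)$, and put
\[
Q_p=A\tau_pA^*.
\]
This is a Markov operator on $L^2(\mu)$ which depends strongly continuously on $p$.

\begin{claim*}
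We have $Q_{\rho p}=Q_p$ for all $\rho\in U$ and $p\in\hat R$.
\end{claim*}
\begin{proof}
Write $T_gk=k\circ g$ for $k\in L^2(\mu)$. The intertwining property of $A$ gives
\[
T_g^{-1}Q_pT_g=Q_{\rho p}\qquad\text{for }(g,\rho)\in G_0.
\]
If $p$ has finite $U$-orbit, it follows that $Q_p$ commutes with a subgroup of finite index in $G$. By Lemma \ref{lem:index} it commutes with $G$, so $Q_{\rho p}=Q_p$ for all $\rho\in U$. Such points $p$ are dense, and the claim follows by continuity.
\end{proof}

Put $m(\beta)=\big|\int\phi_1\overline{\phi_\beta}\,d\mu\big|^2$. These are the squared moduli of the Fourier coefficients of $A^*\phi_1$. Hence $m$ is summable on $R$, and
\[
\int(Q_p\phi_1)\,\overline{\phi_1}\,d\mu=\sum_{\beta\in R}m(\beta)\,p(\beta).
\]
By the claim, this function of $p$ is $U$-invariant, so $m(\rho)=m(1)$ for every $\rho\in U$. As $U$ is infinite, $m(1)=0$. Thus $\phi_1=0$, contradicting Proposition \ref{prop:phi} a).

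The assertion about MSJ is the case in which $C$ is the image of $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
Consider a sequence of off-diagonal joinings defined by tuples $(g_1,\dots,g_N)$ in $G$ with $g_i^{-1}g_j\to\infty$ for $i\neq j$. The space of $N$-fold self-joinings is compact for convergence on measurable rectangles, and by mixing every limit point is pairwise independent. By Fact \ref{fact:erg}, so are almost all of its ergodic components. By Theorem \ref{mainA}, these equal $\mu^{\times N}$. So the sequence converges to $\mu^{\times N}$.
\end{proof}

\section{Actions of multiplicative groups of fields}\label{sec:fields}

Let $K$ be a countably infinite field, and let $\hat K$ be the dual of its additive group, with Haar measure $m_K$. The group $K^\times$ acts on $\hat K$ by $(\alpha p)(\beta)=p(\alpha\beta)$. This action is mixing, because for nonzero $\beta,\beta'$ the integral $\int p(\alpha\beta)\overline{p(\beta')}\,dm_K(p)$ vanishes for all but one $\alpha$.

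\begin{prop}\label{prop:field}
Every two-fold self-joining of $(\hat K,K^\times,m_K)$ is a countable convex combination of $m_K\times m_K$ and the joinings $\Delta_\alpha$ on the graphs $\{(p,\alpha p):p\in\hat K\}$, $\alpha\in K^\times$.
\end{prop}
\begin{proof}
Let $\nu$ be a self-joining, and let $\hat\nu$ be its Fourier transform on $K^2$. The graph of $\alpha$ is the annihilator of the line $\ell_\alpha=\{(\alpha\beta,-\beta):\beta\in K\}$. By invariance, $\hat\nu$ takes a constant value $s_\alpha$ on $\ell_\alpha\setminus\{0\}$.

The averages of the characters in $\ell_\alpha$ along a F{\o}lner sequence of this infinite group converge pointwise to the indicator of its annihilator. So $s_\alpha$ is the $\nu$-measure of the graph of $\alpha$. Distinct graphs meet only at the identity, which is $\nu$-null, and hence $\sum_\alpha s_\alpha\leq1$. Also, $\hat\nu$ vanishes at the nonzero points of the two coordinate axes. Comparing Fourier transforms, we get
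\[
\nu=\sum_{\alpha\in K^\times}s_\alpha\Delta_\alpha+\Big(1-\sum_{\alpha\in K^\times}s_\alpha\Big)\,m_K\times m_K.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainC}]
iii)$\implies$ii). Let $G$ act through $K^\times/\Phi$ on the orbit space $X=\hat K/\Phi$, with the image $\mu$ of $m_K$. The action of $K^\times/\Phi$ on $X$ is mixing. Every two-fold self-joining of $X$ lifts to one of $\hat K$, so $X$ has two-fold MSJ by Proposition \ref{prop:field}.

Let $p,p'\in\hat K$ be independent with law $m_K$. The law of $(\Phi p,\Phi p',\Phi(pp'))$ is an ergodic, pairwise independent self-joining of $X$. Given the first two coordinates, the third takes only finitely many values. As $\mu$ is non-atomic, this joining is not $\mu^{\times3}$, so $X$ does not have three-fold MSJ.

The implication ii)$\implies$i) is immediate.

i)$\implies$iii). Sections \ref{sec:geom} and \ref{sec:lin} apply to an action as in i), and its centralizer $C$ is a quotient of $G$. The division ring $K$ is infinite by Lemma \ref{lem:Gt}.

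Let $D\subset\Gamma$ consist of those $\gamma$ for which $L_\gamma$ has the form $\diag(\alpha,\alpha')$, and define a homomorphism $\chi:D\to K^\times$ by $\chi(\gamma)=\alpha$. Proposition \ref{prop:trans} also holds with $y$ and $z$ interchanged, so $L(\Gamma)$ contains all elementary matrices in the coordinates $e_y,e_z$. Each $\diag(\alpha,\alpha^{-1})$ is a product of these, and so $\chi$ is onto.

Every $\gamma\in D$ satisfies $\gamma y=Sy$ and $\gamma z=S'z$ for unique $S,S'\in C$. Since $C$ is abelian, $\gamma\mapsto(S,S')$ is a homomorphism $D\to C\times C$. It is onto by Lemma \ref{lem:move}, and its kernel is $D_0$. By Lemma \ref{lem:finite}, $\Phi=\chi(D_0)$ is a finite normal subgroup of $K^\times$, and $\chi$ induces a surjection $C\times C\to K^\times/\Phi$. This surjection is trivial on the second factor, by Lemma \ref{lem:move} with $(p,q,q')=(y,z,S'z)$. Hence $G$ maps onto $K^\times/\Phi$.

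It remains to show that $K$ is commutative, for which we use a standard argument. As $K^\times/\Phi$ is abelian, each $\alpha\in K^\times$ has finitely many conjugates. So its centralizer $K_\alpha$ is a division subring such that $K_\alpha^\times$ has finite index in $K^\times$. In particular $K_\alpha$ is infinite, while $K$, as a vector space over $K_\alpha$, has only finitely many one-dimensional subspaces. This forces $K_\alpha=K$.
\end{proof}

For example, taking $K=\mathbb Q$ and $\Phi=\{\pm1\}$ gives a mixing action of $\bigoplus_{n\geq1}\Z$ with two-fold but not three-fold MSJ. Taking $K=\bigcup_n\mathbb F_{2^{2^n}}$ gives such an action of $\bigoplus_{n\geq0}\Z/(2^{2^n}+1)\Z$, since the Fermat numbers are pairwise coprime. On the other hand, no group of bounded exponent satisfies iii). So for groups such as $\bigoplus_{n\geq1}\Z/2\Z$, two-fold MSJ imply MSJ of all orders.

\end{document}
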